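# There are no generalized quadrangles of order $(s,s^2-s)$ or $(s,s^2-s-1)$ for $s\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generalized quadrangle of order $(s,s^2-s)$ exists only for $s=2$, and that one of order $(s,s^2-s-1)$ exists only for $s\in\{2,3\}$. Hence a finite generalized quadrangle of order $(s,t)$ with $s\ge4$ has $t=s^2$ or $t\le s^2-2s$. This improves the classical alternative $t=s^2$ or $t\le s^2-s$. In particular there are no generalized quadrangles of order $(4,11)$ or $(4,12)$, which completes the list of orders with five points on a line. The proofs use no symmetry assumption and no computer.

## 1. Introduction

A *generalized quadrangle of order $(s,t)$*, or $\mathrm{GQ}(s,t)$, where $s,t\ge1$, is a finite point-line geometry with the following properties:

- Each line has $s+1$ points and each point is on $t+1$ lines.
- Two points are on at most one line.
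- A point not on a line $\ell$ is collinear with exactly one point of $\ell$.

A central problem of the subject is to decide which orders occur.

### Previous results

Let $s\ge2$. The classical restrictions [10, 1.2.2, 1.2.3, 1.2.5] are:

- $s+t$ divides $st(s+1)(t+1)$;
- $t\le s^2$ (Higman's inequality);
- if $t\ne s^2$, then $t\le s^2-s$.

The first two and the dual of the second remain the standard feasibility conditions; see for example [4, Section 2.1]. For every $s\ge 3$, both $t=s^2-s$ and $t=s^2-s-1$ satisfy all these conditions. They are the two largest feasible values below $s^2$.

In these two families, quadrangles of orders $(2,1)$, $(2,2)$ and $(3,5)$ exist. Dixmier and Zara proved that there is no $\mathrm{GQ}(3,6)$ (see [10, Chapter 6]), and Haemers [7] excluded every strongly regular graph with the corresponding parameters. To my knowledge, no case with $s\ge4$ had been decided.

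The smallest cases, $(4,11)$ and $(4,12)$, are the two orders with $s=4$ left open by Payne and Thas [10, Chapter 6]. Adm et al. [1] record that the family $(s,s^2-s)$ is open for all $s\ge 4$, and study ovoids in a hypothetical example. Afton and Swartz [2] proved that a $\mathrm{GQ}(4,12)$ could be neither point-transitive nor line-transitive. They also excluded line-transitivity for $\mathrm{GQ}(s,s^2-s)$ when $s>2$ and $s^2-s+1$ is prime.

### New results

We settle both families.

**Theorem A.** Let $s\ge2$. A $\mathrm{GQ}(s,s^2-s)$ exists if and only if $s=2$.

**Theorem B.** Let $s\ge2$. A $\mathrm{GQ}(s,s^2-s-1)$ exists if and only if $s\in\{2,3\}$.

**Corollary C.** If a $\mathrm{GQ}(s,t)$ exists and $s\ge4$, then $t=s^2$ or $t\le s^2-2s$.

**Corollary D.** A $\mathrm{GQ}(4,t)$ exists if and only if $t\in\{1,2,4,6,8,16\}$.

The bound $s^2-2s$ is attained by the Hermitian quadrangle of order $(4,8)$. The dual statements follow by interchanging points and lines. The existence assertions are classical [10, Chapter 3], so only nonexistence needs proof.

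### Method

The starting point is the method that Mohammadian and Tayfeh-Rezaie [9], following Bondarenko and Radchenko [3], applied to a family of diamond-free strongly regular graphs. The neighbourhood of a vertex in such a graph is a disjoint union of cliques, so its Gram matrix in an eigenspace representation can be inverted explicitly. In their family the neighbourhood spans the representation. From this they obtain an automorphism at each vertex, then a transitive abelian group, and finally an arithmetic obstruction.

In our quadrangles the neighbourhood does not span. The same explicit inversion now attaches to each point an *orthogonal projection* instead of an automorphism. For the two values of $t$ above, these projections depend linearly on the point, through the cubic form of the Norton algebra [5]. Symmetry of that form produces a commuting family of projections, and integrality again gives an arithmetic obstruction.

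## 2. The representation and the local formula

Fix a $\mathrm{GQ}(s,t)$ with $s\ge2$. Write $x\sim y$ if $x$ and $y$ are distinct collinear points, and call them *neighbours*. The word *noncollinear* always refers to distinct points. Two noncollinear points have $t+1$ common neighbours.

There are $(s+1)(st+1)$ points. The adjacency matrix $A$ of the collinearity graph has eigenvalues $s(t+1)$, $s-1$ and $-t-1$. The first is simple, and the last has multiplicity
$$g=\frac{s^2(st+1)}{s+t}\tag{1}$$
(see [6, Section 10.8]). Put $\theta=s+t$.

Let $\kappa\in\{1,\frac1{s+1}\}$ and $h=\kappa(s+1)-1$. The matrix
$$G=(s-1)I-A+\kappa J$$
has eigenvalue $h(st+1)\ge 0$ on the all-one vector. Its other eigenvalues are $\theta$, with multiplicity $g$, and $0$. So $G$ is the Gram matrix of a spanning set of a Euclidean space $V$. We identify the points with these vectors. Thus
$$\langle x,y\rangle=\begin{cases}\kappa+s-1&\text{if }x=y,\\ \kappa-1&\text{if }x\sim y,\\ \kappa&\text{otherwise.}\end{cases}$$

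The sum of the points of any line has inner product $h$ with every point. Hence this sum is a vector $u$ independent of the line. Comparing inner products with points also gives
$$\sum_w w=(st+1)u,\tag{2}$$
where $w$ runs over all points.

Write $ab^{\mathsf T}$ for the operator $c\mapsto\langle b,c\rangle a$, and define
$$F=\sum_w ww^{\mathsf T},\qquad M_a=\sum_w\langle a,w\rangle\,ww^{\mathsf T}\quad(a\in V).$$
The eigenvalues of $F$ are the nonzero eigenvalues of $G$, with the same multiplicities. The trilinear form
$$T(a,b,c)=\langle M_ab,c\rangle=\sum_w\langle a,w\rangle\langle b,w\rangle\langle c,w\rangle$$
is symmetric. In particular $M_ab=M_ba$.

For a point $x$, let $U_x$ be the span of the differences $p-q$, where $p$ and $q$ are neighbours of $x$ on a common line through $x$. Let $\Pi_x$ be the orthogonal projection onto $U_x$. When $x$ is fixed and $p\sim x$, put
$$\bar p=p-\frac{u-x}{s}.$$

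**Lemma 1.** The space $U_x$ is spanned by the vectors $\bar p$. It is orthogonal to $x$ and $u$, and has dimension $(s-1)(t+1)$. Moreover,
$$\sum_{p\sim x}\bar p=0,\qquad \sum_{p\sim x}\bar p\,\bar p^{\mathsf T}=s\Pi_x,\tag{3}$$
and
$$M_x=\kappa F+(s-1)xx^{\mathsf T}-s\Pi_x-\frac{t+1}{s}(u-x)(u-x)^{\mathsf T}.\tag{4}$$

*Proof.* The vector $(u-x)/s$ is the average of the $s$ neighbours of $x$ on any line through $x$. So the $\bar p$ lie in $U_x$, span it, and sum to zero.

Each difference $p-q$ in the definition of $U_x$ is orthogonal to $x$ and to $u$. It is also orthogonal to the neighbours of $x$ on the other lines through $x$, since these are collinear with neither $p$ nor $q$.

Consequently, for any $p,q\sim x$, the number $\langle\bar p,\bar q\rangle=\langle\bar p,q\rangle$ equals $s\delta_{pq}-1$ if $p$ and $q$ are on the same line through $x$, and equals $0$ otherwise. The Gram matrix of the $\bar p$ therefore consists of $t+1$ diagonal blocks $sI_s-J_s$. Its only nonzero eigenvalue is $s$, with multiplicity $(s-1)(t+1)$. This gives the dimension and (3).

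By definition,
$$M_x=\kappa F+(s-1)xx^{\mathsf T}-\sum_{p\sim x}pp^{\mathsf T}.$$
Substituting $p=\bar p+(u-x)/s$ and using (3) gives (4). ∎

Both proofs use the following elementary facts.

**Lemma 2.** Let $H$ be a Euclidean space.

(a) If orthogonal projections $Q_1,\dots,Q_m$ on $H$ sum to $I$, then $Q_jQ_i=0$ for $i\ne j$.

(b) Let $\tau$ be a symmetric trilinear form on $H$, and define $N_a$ by $\langle N_ab,c\rangle=\tau(a,b,c)$. Let $Q$ be an orthogonal projection such that $N_aQ=0$ for all $a\in\ker Q$. Then $Q$ commutes with $N_c$ for every $c\in H$.

*Proof.* (a) For $b\in\operatorname{im}Q_i$ we have $|b|^2=\sum_j|Q_jb|^2=|b|^2+\sum_{j\ne i}|Q_jb|^2$.

(b) For $a\in\ker Q$ and $b\in\operatorname{im}Q$ we have $\langle N_cb,a\rangle=\langle N_ab,c\rangle=0$. So the symmetric operator $N_c$ preserves $\operatorname{im}Q$, and hence also $\ker Q$. ∎

## 3. Proof of Theorem A

Let $t=s^2-s$ and take $\kappa=1$. Then $\theta=s^2$, and for every point $x$,
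$$|x|^2=\langle u,x\rangle=s,\qquad |u|^2=s(s+1),\qquad |u-x|^2=s^2.$$
By (2), $Fu=s(st+1)u$. All remaining eigenvalues of $F$ equal $s^2$. Therefore
$$F=s^2I+(s-1)^2uu^{\mathsf T}.\tag{5}$$

The neighbours of $x$ span the orthogonal sum $U_x\oplus\mathbb R(u-x)$. Let $P_x$ be the orthogonal projection onto its orthogonal complement:
$$P_x=I-\Pi_x-\frac1{s^2}(u-x)(u-x)^{\mathsf T}.$$
Since $x$ is orthogonal to its neighbours, $P_xx=x$. Since $P_x(u-x)=0$, it follows that
$$P_xu=x.\tag{6}$$

**Step 1: the $P_x$ come from a symmetric trilinear form.** Substituting (5) and the definition of $P_x$ in (4) gives
$$M_x=sP_x+(s^2-s)I+(s-1)^2uu^{\mathsf T}+(s-1)xx^{\mathsf T}-\frac ts(u-x)(u-x)^{\mathsf T}.$$
Because $t/s=s-1$, the terms in $xx^{\mathsf T}$ cancel:
$$M_x=sP_x+(s-1)\big(sI+ux^{\mathsf T}+xu^{\mathsf T}\big)+(s-1)(s-2)uu^{\mathsf T}.\tag{7}$$
Define a symmetric trilinear form $\tau$ on $V$ by
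$$\begin{aligned}s\,\tau(a,b,c)={}&T(a,b,c)-(s-1)\big(\langle u,a\rangle\langle b,c\rangle+\langle u,b\rangle\langle a,c\rangle+\langle u,c\rangle\langle a,b\rangle\big)\\&-\frac{(s-1)(s-2)}s\langle u,a\rangle\langle u,b\rangle\langle u,c\rangle,\end{aligned}$$
and let $N_a$ be the associated operators. By (7) and $\langle u,x\rangle=s$, we have $N_x=P_x$ for every point $x$.

**Step 2: the $P_x$ commute.** By (6), $N_ux=N_xu=x$ for every point $x$, so $N_u=I$. Hence $\sum_{x\in\ell}P_x=I$ for every line $\ell$. By Lemma 2(a), $N_pP_x=P_pP_x=0$ whenever $p\sim x$.

The neighbours of $x$ span $\ker P_x$. So Lemma 2(b) shows that $P_x$ commutes with every $N_c$, and in particular with every $P_y$.

**Step 3: integrality.** Choose an orthonormal basis $(f_i)$ of $V$ consisting of common eigenvectors of the $P_x$. Write $P_xf_i=\chi_i(x)f_i$, where $\chi_i(x)\in\{0,1\}$, and put $u_i=\langle u,f_i\rangle$. By (6),
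$$\langle x,f_i\rangle=\chi_i(x)\,u_i.$$
The points span $V$, so $u_i\neq0$. Summing over $x$ and using (2) gives $\sum_x\chi_i(x)=st+1$.

Now compute $\langle Ff_i,f_i\rangle$ from the definition of $F$ and from (5):
$$(st+1)u_i^2=s^2+(s-1)^2u_i^2.$$
Thus $u_i^2=s/(s^2-2s+2)$ for every $i$. For noncollinear points $x,y$ we obtain
$$1=\langle x,y\rangle=\frac{s}{s^2-2s+2}\sum_i\chi_i(x)\chi_i(y).$$
The sum is an integer, so $s$ divides $s^2-2s+2$. Hence $s=2$. ∎

## 4. Proof of Theorem B

Let $t=s^2-s-1$ and take $\kappa=1/(s+1)$. Put $d=t+1=s(s-1)$. Then
$$\theta=s^2-1,\qquad st+1=(s-1)\theta,\qquad \dim V=g=sd,\qquad u=0,\qquad F=\theta I.$$
There are $\theta^2$ points, each of squared length $s^2/(s+1)$.

In this section put
$$E_x=U_x^\perp,\qquad P_x=I-\Pi_x.$$
By Lemma 1, $x\in E_x$ and $\dim E_x=d$. The terms in $xx^{\mathsf T}$ in (4) cancel again, leaving
$$M_x=sP_x-I.\tag{8}$$
In particular $M_xx=(s-1)x$.

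The $P_x$ do not commute in this case. We shall construct commuting projections inside a single space $E_x$.

### 4.1. The spaces $E_x$

The proof of the next lemma is the Naimark complement argument, familiar from frame theory and from work on sums of projections (cf. [8]).

**Lemma 3.** If $p\sim x$, then $P_xP_pP_x=s^{-2}P_x$.

*Proof.* Let $\ell$ be the line through $x$ and $p$. Its points sum to zero, so (8) gives
$$\sum_{y\in\ell}P_y=\frac{s+1}{s}I.$$
For $y\in\ell$, let $B_y$ be an $sd\times d$ matrix whose columns form an orthonormal basis of $E_y$. Put these side by side to form an $sd\times(s+1)d$ matrix $B$. Then $BB^{\mathsf T}=\frac{s+1}sI$, so
$$K=\frac{s+1}sI-B^{\mathsf T}B$$
is positive semidefinite of rank $d$.

Write $K=Z^{\mathsf T}Z$, where $Z$ is a row of $s+1$ square blocks $Z_y$ of size $d$. The diagonal blocks of $K$ give $Z_y^{\mathsf T}Z_y=I/s$. Since $Z_y$ is square, also $Z_yZ_y^{\mathsf T}=I/s$. The off-diagonal blocks give $B_x^{\mathsf T}B_p=-Z_x^{\mathsf T}Z_p$. Therefore
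$$B_x^{\mathsf T}P_pB_x=Z_x^{\mathsf T}Z_pZ_p^{\mathsf T}Z_x=s^{-2}I.\qquad∎$$

**Lemma 4.** If $c\in U_x$, then $P_xM_cP_x=0$. If $a\in E_x$, then $M_a$ preserves $E_x$ and $U_x$. For $a,b\in E_x$,
$$\operatorname{tr}(M_a|_{E_x})=-\operatorname{tr}(M_a|_{U_x})=\frac{(s-1)\theta}{s}\langle a,x\rangle,\tag{9}$$
$$\operatorname{tr}(M_a^2|_{U_x})=\frac{(s-1)\theta}{s}|a|^2,\tag{10}$$
$$\operatorname{tr}(M_aM_b|_{E_x})=\frac{(s-1)^2\theta}{s}\langle a,b\rangle.\tag{11}$$

*Proof.* For $p\sim x$ we have $\bar p=p+x/s$. By (8),
$$M_{\bar p}\,a=sP_pa-a/s\qquad(a\in E_x).\tag{12}$$
Lemma 3 gives $P_xM_{\bar p}P_x=0$. The $\bar p$ span $U_x$, so the first assertion follows. It says that $T(U_x,E_x,E_x)=0$, and symmetry of $T$ gives the second assertion.

By (8), $\operatorname{tr}M_y=sd-sd=0$ for every point $y$. Hence $\operatorname{tr}M_a=0$ for all $a\in V$. Also, for all $a,b\in V$,
$$\operatorname{tr}(M_aM_b)=\sum_w\langle b,w\rangle\,T(a,w,w)=(s-1)\sum_w\langle b,w\rangle\langle a,w\rangle=(s-1)\theta\langle a,b\rangle.\tag{13}$$
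Since $P_x=(I+M_x)/s$, these two facts give (9).

Let $a\in E_x$ and $p\sim x$. Lemma 3 gives $|P_pa|^2=|a|^2/s^2$, so (12) gives $|M_{\bar p}\,a|^2=\theta|a|^2/s^2$. The point $x$ has $sd$ neighbours, so by (3),
$$\operatorname{tr}(M_a^2\Pi_x)=\frac1s\sum_{p\sim x}|M_a\bar p|^2=\frac1s\sum_{p\sim x}|M_{\bar p}\,a|^2=\frac{d\theta}{s^2}|a|^2.$$
This is (10). Subtracting it from (13) with $b=a$, and polarizing, gives (11). ∎

### 4.2. Commuting projections on $E_x$

Fix a point $x$ for the rest of the proof. For every point $y$ define
$$e_y=\frac{x+sP_xy}{\theta}\in E_x,\qquad L_y=M_{e_y}|_{E_x}.$$
The vector $\theta e_y$ differs from $x+sy$ by an element of $U_x$. So Lemma 4 and (8) give
$$L_ya=\frac1\theta P_xM_{x+sy}\,a=\frac{s^2P_xP_ya-a}{s^2-1}\qquad(a\in E_x).\tag{14}$$
In particular $L_x=I$, and $L_y=0$ for $y\sim x$ by Lemma 3.

Suppose now that $y$ is noncollinear with $x$, and let $C$ be the set of their $d$ common neighbours. For $p\sim x$, the number $\langle\bar p,y\rangle$ equals $\frac1s-1$ if $p\in C$, and equals $\frac1s$ otherwise. Hence (3) gives
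$$s\Pi_xy=-\sum_{p\in C}\bar p=-(s-1)x-\sum_{p\in C}p,$$
and therefore
$$\theta e_y=s(x+y)+\sum_{p\in C}p.\tag{15}$$

This expression is symmetric in $x$ and $y$, so $e_y\in E_x\cap E_y$. The definition of $e_y$ gives $\langle e_y,x\rangle=s/\theta$, and by symmetry $\langle e_y,y\rangle=s/\theta$. Since $e_y\in E_x$, for every point $z$ we have
$$\langle e_y,e_z\rangle=\frac{\langle e_y,x+sz\rangle}{\theta}=\frac{s}{\theta^2}\big(1+\theta\langle e_y,z\rangle\big).\tag{16}$$
Taking $z=y$ gives
$$|e_y|^2=\frac{s}{(s-1)\theta}.\tag{17}$$

**Lemma 5.** Every $L_y$ is an orthogonal projection.

*Proof.* We may assume that $y$ is noncollinear with $x$. Put $M=M_{e_y}$ and $D=E_x\cap E_y$. Since $e_y\in D$, Lemma 4 applies at both $x$ and $y$. So $M$ commutes with $P_x$ and $P_y$. By (9)–(11) and (17),
$$\operatorname{tr}(M|_{E_y})=\operatorname{tr}(M^2|_{E_y})=s-1,\qquad \operatorname{tr}(M|_{U_x})=1-s,\qquad \operatorname{tr}(M^2|_{U_x})=1.$$

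By (14), $M$ is the identity on $D$. Let $E'$ be the orthogonal complement of $D$ in $E_y$. It is $M$-invariant, and
$$\operatorname{tr}(M|_{E'})=\operatorname{tr}(M^2|_{E'})=j,\qquad\text{where } j=s-1-\dim D.$$
The number $j$ is an integer, and it is nonnegative because $M$ is symmetric.

The projection $\Pi_x$ has kernel $E_x$, so it is injective on $E'$. It also commutes with $M$. Hence $U'=\Pi_xE'$ is an $M$-invariant subspace of $U_x$, and $M|_{U'}$ is similar to $M|_{E'}$.

Let $U''$ be the orthogonal complement of $U'$ in $U_x$. It is $M$-invariant, and
$$\operatorname{tr}(M|_{U''})=1-s-j<0,\qquad \operatorname{tr}(M^2|_{U''})=1-j.$$
The first relation shows that $M|_{U''}\ne0$. The second then gives $1-j>0$. So $j=0$, and $M|_{E'}=0$.

Thus $M|_{E_y}$ is the orthogonal projection onto $D$. By (15), interchanging $x$ and $y$ does not change $M$. So $L_y=M|_{E_x}$ is the orthogonal projection of $E_x$ onto $D$. ∎

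**Lemma 6.** The projections $L_y$ commute with one another.

*Proof.* For each line $\ell$ we have $\sum_{z\in\ell}e_z=(s+1)x/\theta=e_x$. Hence $\sum_{z\in\ell}L_z=I$. By Lemmas 5 and 2(a), $L_zL_y=0$ whenever $z\sim y$.

Let $a\in\ker L_y$. By (14), $P_xP_ya=a/s^2$. So $P_x\Pi_ya=(1-s^{-2})a$, and therefore $a\in P_xU_y$. The space $U_y$ is spanned by differences $z-z'$ of neighbours of $y$, and
$$P_x(z-z')=\frac\theta s(e_z-e_{z'}).$$
Thus $a$ is a linear combination of vectors $e_z$ with $z\sim y$. It follows that $(M_a|_{E_x})L_y=0$.

Now apply Lemma 2(b) to the restriction of $T$ to $E_x$, with $Q=L_y$. It shows that $L_y$ commutes with $M_c|_{E_x}$ for every $c\in E_x$, and in particular with every $L_z$. ∎

### 4.3. Integrality

Fix $y$ noncollinear with $x$. For each point $z$ put
$$\beta(z)=1+\theta\langle e_y,z\rangle.$$
By (15), $\theta e_y$ is a sum of $2s+d=s(s+1)$ points, counted with multiplicity. The inner product of any two points lies in $\frac1{s+1}+\mathbb Z$. Hence $\beta(z)$ is an integer.

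By (11) and (16),
$$\operatorname{tr}(L_yL_z)=\frac{s-1}{s+1}\,\beta(z).$$
A product of commuting projections is a projection, so the left side is a nonnegative integer. Therefore $\beta(z)\ge0$, and $s+1$ divides $2\beta(z)$. In particular, either $\beta(z)=0$ or $\beta(z)\ge(s+1)/2$. So
$$\beta(z)^2\ge\frac{s+1}2\,\beta(z)\qquad\text{for every point }z.\tag{18}$$

There are $\theta^2$ points, they sum to zero, and $F=\theta I$. Together with (17), this gives
$$\sum_z\beta(z)=\theta^2,\qquad \sum_z\beta(z)^2=\theta^2+\theta^3|e_y|^2=\theta^2\,\frac{2s-1}{s-1}.$$
Summing (18) over all points yields
$$\frac{2s-1}{s-1}\ge\frac{s+1}2,$$
that is, $s^2-4s+1\le0$. Hence $s\le3$. ∎

## 5. The corollaries

*Proof of Corollary C.* Write $s+t=s^2-m$. Higman's inequality gives $m\ge-s$.

By (1), $s+t$ divides $s^2(st+1)$. Modulo $s+t$ we have $t\equiv-s$ and $s^2\equiv m$. So $s^2-m$ divides $m(m-1)$.

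Theorems A and B exclude $m=0$ and $m=1$. Hence $m(m-1)$ is positive, so $m^2-m\ge s^2-m$ and $|m|\ge s$. If $m=-s$, then $t=s^2$. Otherwise $m\ge s$ and $t\le s^2-2s$. ∎

*Proof of Corollary D.* By Corollary C, $t=16$ or $t\le8$. By (1), $t+4$ divides $240$, which excludes $t=3,5,7$.

The values $t=1,2,4,6,8,16$ are realized, respectively, by the $5\times5$ grid, $H(3,4)$, $W(4)$, $AS(5)$, $H(4,4)$ and $Q(5,4)$; see [10, Chapter 3]. ∎

**Remark.** The proofs use the lines of the quadrangle. They do not exclude non-geometric strongly regular graphs with the same parameters, such as $(225,48,3,12)$ or $(245,52,3,13)$.
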